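\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cl}{\operatorname{Cl}}

\begin{document}

\title[Boundary regularity without pseudoconvexity]{Smooth extension of proper holomorphic mappings without pseudoconvexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every proper holomorphic map from a smoothly bounded domain of finite type in $\C^n$ onto an arbitrary smoothly bounded domain in $\C^n$ extends smoothly to the boundary. Neither domain is assumed pseudoconvex, and no boundary regularity of the map is assumed. Points of infinite type are allowed if they carry holomorphic vector fields that are nearly normal to the boundary.
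\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Schwarz reflection principle in the smooth category. Most of its versions start from a CR-map with some initial regularity. For instance, Kossovskiy, Lamel and Xiao \cite{KLX} obtain smoothness and analyticity of transversal $C^2$ CR-maps of codimension one into Levi-degenerate hypersurfaces. In equal dimensions one expects that no initial regularity is needed. The basic question, stated for example as Question~1 in \cite{DP2}, is whether every proper holomorphic map between bounded domains in $\C^n$ with $C^\infty$ boundaries is $C^\infty$ up to the boundary.

Fefferman \cite{Fe} gave a positive answer for biholomorphisms of strongly pseudoconvex domains. After the work of Bell--Ligocka \cite{BL} and Bell \cite{Be}, it was shown by Bell--Catlin \cite{BC} and Diederich--Forn\ae ss \cite{DF3} that the answer is positive if both domains are pseudoconvex and the Bergman projection of the source is globally regular. By Catlin's theorem \cite{Ca}, this covers pseudoconvex sources of finite type.

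Far less is known without pseudoconvexity. The $\bar\partial$-Neumann theory is then unavailable, and the Bergman projection can be irregular \cite{Ba1}. Progress has come mainly from Segre varieties, which require real-analytic boundaries. For such boundaries, holomorphic extension was proved in the pseudoconvex case \cite{BR, DF4}, in dimension two \cite{DP1}, for algebraic targets \cite{Sh}, for maps continuous up to the boundary \cite{DP3}, and for maps that extend as correspondences \cite{PS}. We refer to \cite{PSS} for a survey.

Our main result removes pseudoconvexity from the finite type theorem. Throughout, $n\ge2$, ``smooth'' means $C^\infty$, smoothly bounded domains are bounded, and type is understood in the sense of D'Angelo \cite{DA}.

\begin{theorem}\label{T1}
Let $D,D'\subset\C^n$ be smoothly bounded domains, and assume that $D$ is of finite type. Then every proper holomorphic map $f\colon D\to D'$ extends smoothly to $\overline D$.
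\end{theorem}

Nothing beyond smoothness is required of $D'$. The condition on $D$ can also be relaxed. Let $\varrho$ be a smooth defining function of $D$, positive in $D$.

\begin{definition}
A compact set $E\subset\partial D$ is {\em untwisted} if for every $\eta>0$ there is a holomorphic vector field $Z=\sum Z_j\,\partial/\partial z_j$ in a neighborhood of $E$ such that $|\mathrm{Im}\,Z\varrho|<\eta\,\mathrm{Re}\,Z\varrho$ on $E$.
\end{definition}

The set of points of infinite type of $\partial D$ is compact \cite{DA}.

\begin{theorem}\label{T2}
Let $D,D'\subset\C^n$ be smoothly bounded domains, and assume that the set of points of infinite type of $\partial D$ is untwisted. Then every proper holomorphic map $f\colon D\to D'$ extends smoothly to $\overline D$. If $f$ is biholomorphic, it extends to a diffeomorphism $\overline D\to\overline{D'}$.
\end{theorem}

For biholomorphisms it is therefore enough that one of the two domains satisfies the hypothesis. For pseudoconvex domains, conditions of this kind go back to Boas \cite{Bo} and Boas--Straube \cite{BS}.

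\begin{example}
If every continuous function on $E$ is a uniform limit of functions holomorphic near $E$, then $E$ is untwisted: approximate the coefficients of the normal field. This applies if $E$ is totally disconnected or lies in a totally real submanifold \cite{HW}. It also applies if $E$ has two-dimensional Hausdorff measure zero, by the Hartogs--Rosenthal theorem in each coordinate and the Stone--Weierstrass theorem.
\end{example}

\begin{example}
An untwisted set may contain open Levi-flat pieces. For instance, a constant field $Z$ works for any compact set on which the inner unit normal is constant.
\end{example}

The first step of the proof holds for all smoothly bounded domains. Write $\delta$ and $\delta'$ for the distances to $\partial D$ and $\partial D'$.

\begin{theorem}\label{T3}
Let $f\colon D\to D'$ be a proper holomorphic map between smoothly bounded domains in $\C^n$. There are $A,C\ge1$ such that
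\[ C^{-1}\delta(z)^{A}\le\delta'(f(z))\le C\,\delta(z)^{1/A},\qquad z\in D. \]
\end{theorem}

For pseudoconvex domains this is the classical consequence \cite{Ra} of the exhaustion functions of \cite{DF1}. As a by-product of Theorem \ref{T1} we also obtain the real-analytic statement conjectured in \cite{DP2}.

\begin{corollary}\label{cor}
A proper holomorphic map between bounded domains in $\C^n$ with smooth real-analytic boundaries extends holomorphically to a neighborhood of the closure.
\end{corollary}

We do not settle the basic question for all smooth domains. For example, the annulus of infinite type points of a worm domain is not untwisted. Some global hypothesis on the ambient space is necessary, in view of Barrett's examples in complex manifolds \cite{Ba2}.

The proof uses neither the Bergman projection nor the $\bar\partial$-equation. For Theorem \ref{T3} we patch translates of a plurisubharmonic function, as in \cite{KR, De, Ha}. The new point is to build this function from the radius of analyticity of the map, instead of the boundary distance. For smoothness we use Bell's integration by parts \cite{Be} in both domains, with a large parameter that plays the role of Kohn's weight \cite{Ko}. We estimate all the functions $f^\alpha\det f'$ at once, as a single function with values in Fock space. A pointwise inequality (Lemma \ref{fock}) then allows us to differentiate cutoff functions composed with $f$, although $f$ is not known to be continuous up to the boundary.

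Section 2 contains preliminaries, and Theorem \ref{T3} is proved in Section 3. Section 4 deals with the cluster sets of $f^{-1}$, and Section 5 contains the main estimate. The remaining proofs are completed in Section 6.

\section{Preliminaries}

We write $a\lesssim b$ if $a\le Cb$ with a constant $C$ independent of the variables, and $a\asymp b$ if $a\lesssim b\lesssim a$. The unit disc is $\mathbb D$, and $\nabla^m$ denotes the collection of holomorphic derivatives of order $m$. Integrals are taken with respect to Lebesgue measure.

Let $f\colon D\to D'$ be proper, of multiplicity $\mu$, and put $J=\det f'$. Off the analytic set $\Sigma\subset D'$ of critical values, $f$ has local inverses $g_1,\dots,g_\mu$. In particular $J\in L^2(D)$. The coefficients of the polynomial
\[ P_w(z,\xi)=\prod_{i=1}^{\mu}\big((g_i(w)-z)\cdot\xi\big) \]
in $(z,\xi)$ extend across $\Sigma$ and form a bounded holomorphic map $S\colon D'\to\C^N$.

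\begin{lemma}\label{fibers}
For $z\in D$, $w=f(z)$ and $w'\in D'$,
\[ \operatorname{dist}(z,f^{-1}(w'))^\mu\lesssim|S(w')-S(w)|. \]
If $|w'-w|\le\delta'(w)/2$, the right side is $\lesssim|w'-w|/\delta'(w)$.
\end{lemma}

\begin{proof}
By compactness, the supremum on the unit ball of a product of $\mu$ linear forms is comparable to the product of their norms. Since $P_w(z,\cdot)=0$, we get
\[ \prod_i|g_i(w')-z|\lesssim\max_{|\xi|\le1}|P_{w'}(z,\xi)-P_w(z,\xi)|\lesssim|S(w')-S(w)|. \]
The last assertion is Cauchy's estimate.
\end{proof}

Recall that the type $T$ of $p\in\partial D$ is the supremum of $\operatorname{ord}(\varrho\circ\gamma)/\operatorname{ord}(\gamma-p)$ over nonconstant holomorphic germs $\gamma\colon(\C,0)\to(\C^n,p)$. We use the following inequality of D'Angelo \cite{DA}. If $\mathfrak a$ is a proper ideal of finite colength in the ring of holomorphic germs at $0\in\C^n$, then
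\begin{equation}\label{dangelo}
\operatorname{colength}\mathfrak a\le\Big(\sup_\gamma\min_{h\in\mathfrak a}\frac{\operatorname{ord}(h\circ\gamma)}{\operatorname{ord}\gamma}\Big)^n .
\end{equation}

\begin{lemma}\label{discs}
Every point $p\in\partial D$ of finite type has a neighborhood $W$ with the following property, for some $\kappa>0$. If $\varphi\colon\mathbb D\to D$ is holomorphic, $\varphi(0)\in W$ and $\delta\circ\varphi\le\sigma$ on $\mathbb D$, then $|\varphi'(0)|\lesssim\sigma^\kappa$.
\end{lemma}

\begin{proof}
Let $T$ be the type of $p$. Fix an integer $l>T^n$, put $k=2l$, and let $P_0$ be the Taylor polynomial of degree $k$ of $\varrho(p+\cdot)$. We claim that no real polynomial $P$ of degree at most $k$ close to $P_0$ admits a germ $\gamma$ with
\[ \gamma(0)=0,\qquad \gamma'(0)\ne0,\qquad P\circ\gamma=O(|\zeta|^{k+1}). \]
This is a form of D'Angelo's stability theorem, and we recall the argument.

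Suppose that $P_j\to P_0$ admit such germs $\gamma_j$. The ideal
\[ \mathfrak a_j=\{h\in\C[z]:h\circ\gamma_j=O(\zeta^{l+1})\} \]
has colength $l+1$ and contains $\mathfrak m^{l+1}$, where $\mathfrak m=(z_1,\dots,z_n)$. The image of $P_j$ in $(\C[z]/\mathfrak a_j)\otimes\overline{(\C[z]/\mathfrak a_j)}$ is zero. Passing to a limit in the Grassmannian of $\C[z]/\mathfrak m^{l+1}$, we get an ideal $\mathfrak a\supset\mathfrak m^{l+1}$ of colength $l+1$ such that $P_0$ lies in the ideal generated by $\mathfrak a$ and $\bar{\mathfrak a}$. By \eqref{dangelo}, some curve has normalized order of contact greater than $T$ with $\mathfrak a$, and hence with $P_0$. As $k+1>T$, the same holds for $\varrho(p+\cdot)$. This contradiction proves the claim.

Now let $P$ range over a small closed ball around $P_0$, and let the $k$-jet of $\gamma$, with $\gamma(0)=0$, range over a fixed closed ball. The $k$-jet of $P\circ\gamma$ is a polynomial in these data, and it vanishes only where $\gamma'(0)=0$. By the \L ojasiewicz inequality, its norm is $\gtrsim|\gamma'(0)|^L$ for some $L$. Applying this to the Taylor polynomial of $\varrho$ at $\varphi(0)$, we get
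\[ |\varphi'(0)|^L\lesssim\max_{a+b\le k}|\partial^a\bar\partial^b(\varrho\circ\varphi)(0)|. \]
We may assume that $\sigma$ is small. The derivatives of $\varrho\circ\varphi$ of order $k+1$ are uniformly bounded on $\frac12\mathbb D$. Hence its Taylor polynomial of degree $k$ is $O(\sigma)$ on the disc of radius $\sigma^{1/(k+1)}$. Its coefficients are therefore $O(\sigma^{1/(k+1)})$.
\end{proof}

The next lemma is Bell's integration by parts \cite{Be}. It is important that only derivatives of type $(1,0)$ fall on $F$.

\begin{lemma}\label{bell}
Let $V$ be a bounded open set and $Z$ a holomorphic vector field near $\overline V$ with $Z\varrho\ne0$ on $\overline V$. Put $\Lambda=-Z$ and $b=1/Z\varrho$. Let $h\colon V\cap D\to\ell^2$ be holomorphic and square integrable. Let $F\colon V\cap D\to\ell^2$ be smooth, vanish outside a compact subset of $V$, and satisfy $\delta^j\Lambda^jF\in L^2$ for $0\le j\le l$. Then
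\[ \int_D\langle F,h\rangle=\frac1{l!}\int_D\varrho^l\Big\langle b^l\Lambda^lF+\sum_{j<l}a_{jl}\Lambda^jF,\ h\Big\rangle, \]
where the $a_{jl}$ are bounded functions depending only on $Z$ and $\varrho$.
\end{lemma}

\begin{proof}
Put $\mathcal LF=(\Lambda-\sum_i\partial Z_i/\partial z_i)(bF)$. Since $(j+1)\varrho^j=bZ(\varrho^{j+1})$ and $Z\bar h=0$, integration by parts gives
\[ \int_D\varrho^j\langle\mathcal L^jF,h\rangle=\frac1{j+1}\int_D\varrho^{j+1}\langle\mathcal L^{j+1}F,h\rangle,\qquad j<l. \]
There is no boundary term. Indeed, a cutoff at distance $t$ from $\partial D$ produces an error $\lesssim\int_{\delta\lesssim t}\delta^j|\mathcal L^jF||h|$, which tends to $0$ with $t$.
\end{proof}

\section{Proof of Theorem \ref{T3}}

Let $F\colon D\to\C^N$ be holomorphic with $|F|\le1$. For $z\in D$, let $d(z)$ be the largest $r\le1$ such that
\[ |\partial_v^jF(z)|\le j!\,r^{-j}\qquad\text{for all } j\ge1 \text{ and all unit vectors } v, \]
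where $\partial_v=\sum v_i\,\partial/\partial z_i$. Cauchy's estimates give $d\gtrsim\delta$. The Taylor series of $F$ at $z$ is bounded by $2$ on $B(z,d(z)/2)$. So if the segment $[z,z']$ lies in $D$ and $|z-z'|\le d(z)/4$, Cauchy's estimates give
\begin{equation}\label{taylor}
d(z')\ge d(z)/8,\qquad\text{and in particular}\quad|F'(z')|\le 8/d(z).
\end{equation}
Consequently, for every segment $[z,z']\subset D$,
\begin{equation}\label{lip}
d(z)\le8\,d(z')+4|z-z'|.
\end{equation}

\begin{lemma}\label{barrier}
There are $\beta>0$ and a negative plurisubharmonic function $\psi$ on $D$ with $-\psi\lesssim d^\beta$.
\end{lemma}

\begin{proof}
The function $-\log d$ is a locally bounded supremum of plurisubharmonic functions. Its upper regularization $u$ is plurisubharmonic, and $|u+\log d|\le\log8$ by \eqref{taylor}.

Cover $\overline D$ by finitely many balls $V_i$ for which there are unit vectors $\nu_i$ and $s_0>0$ such that
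\[ z+s\nu_i\in D,\quad\delta(z+s\nu_i)\gtrsim s\qquad(z\in V_i\cap D,\ 0\le s\le s_0). \]
Then $d(z+s\nu_i)\gtrsim s$. Applying \eqref{lip} in both directions, we get $d(z+s\nu_i)\asymp d(z)+s$. Hence
\[ |u(z+s\nu_i)+\log(d(z)+s)|\le C_0, \]
with $C_0$ independent of $z$, $s$ and $i$.

Choose $\theta_i\in C_c^\infty(V_i)$ with $0\le\theta_i\le1$ and $\max_i\theta_i=1$ on $\overline D$. Choose $C_1$ so that all the functions $3C_0\theta_i+C_1|z|^2$ are plurisubharmonic, and put
\[ u_s(z)=\max_{i:\,z\in V_i}\big(u(z+s\nu_i)+3C_0\theta_i(z)\big)+C_1|z|^2. \]
Near $\partial V_i$ the $i$-th term does not attain the maximum. So $u_s$ is plurisubharmonic on $D$, and $u_s=-\log(d+s)+O(1)$. Adding $\log s$ and a constant, we obtain plurisubharmonic functions $v_s$, $0<s\le s_0$, with
\begin{equation}\label{vs}
-C_2-\log(1+d/s)\le v_s\le-1-\log(1+d/s).
\end{equation}

Fix $M>81$ with $\log(M/81)>2(C_2+\log82)$, and let $s_j=s_0M^{-j}$. Call $j\ge0$ {\em active} at $z$ if $j=0$ or $d(z)\le s_{j-1}$. Define
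\[ \psi(z)=\max\{2^{-j}v_{s_j}(z):\ j\text{ is active at }z\}. \]
By \eqref{lip}, each point has a neighborhood on which $d$ varies by a factor of at most $81$. Only finitely many indices are active there. Suppose that $j$ is active on part of this neighborhood but not on all of it. Then $s_{j-1}/81\le d\le81s_{j-1}$ throughout. So $j-1$ is active throughout, and $2^{-j}v_{s_j}<2^{-j+1}v_{s_{j-1}}$ by \eqref{vs}. Thus $\psi$ is locally the maximum of a fixed finite family. It is therefore plurisubharmonic and negative.

Where $s_{j+1}<d\le s_j$, we have $\psi\ge2^{-j}v_{s_j}\ge-2^{-j}(C_2+\log2)$. Where $d>s_0$, we have $\psi\ge v_{s_0}$, which is bounded. The lemma follows with $\beta=\log2/\log M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Apply Lemma \ref{barrier} to a constant multiple of $f$. Since $f$ is proper, $w\mapsto\max_{f^{-1}(w)}\psi$ is a negative plurisubharmonic function on $D'$. The Hopf lemma gives
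\[ \delta'(f(z))\lesssim-\psi(z)\lesssim d(z)^\beta. \]
We also have $\delta'(f(z))\lesssim\delta(z)/d(z)$. This is trivial if $\delta(z)>d(z)/4$. Otherwise, integrate \eqref{taylor} along the segment from $z$ to a nearest boundary point, and use that $f$ tends to $\partial D'$ along this segment. The two inequalities together give $\delta'(f(z))^{1+1/\beta}\lesssim\delta(z)$.

For the other estimate, apply Lemma \ref{barrier} on $D'$ to a constant multiple of $S$. This gives $d'$, $\psi'$ and $\beta'$. Let $w=f(z)$. The Hopf lemma for $\psi'\circ f$ yields $\delta(z)\lesssim d'(w)^{\beta'}$.

Suppose that $\delta'(w)\le d'(w)/4$, and let $w'$ tend to $\partial D'$ along a shortest segment from $w$. Then $|S(w')-S(w)|\lesssim\delta'(w)/d'(w)$, while $f^{-1}(w')$ tends to $\partial D$. By Lemma \ref{fibers},
\[ \delta(z)^\mu\lesssim\delta'(w)/d'(w). \]
This inequality is trivial if $\delta'(w)>d'(w)/4$. Hence $\delta(z)^{\mu+1/\beta'}\lesssim\delta'(w)$.
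\end{proof}

\section{Cluster sets of the inverse}

For $w\in\overline{D'}$, put
\[ \Cl(w)=\{z\in\overline D:\ z_j\to z\text{ and }f(z_j)\to w\text{ for some sequence }z_j\in D\}. \]
This set is compact. It equals $f^{-1}(w)$ if $w\in D'$, and it lies in $\partial D$ if $w\in\partial D'$. Every neighborhood of $\Cl(w)$ contains $f^{-1}(B)$ for some ball $B$ centered at $w$.

\begin{proposition}\label{cluster}
Let $I$ be the set of points of infinite type of $\partial D$. For every $w\in\overline{D'}$, the set $\Cl(w)\setminus I$ has at most $\mu$ points.
\end{proposition}

\begin{proof}
For a real function $\theta\in C_c^\infty(\C^n\setminus I)$, put $s(w)=\max_{f^{-1}(w)}\theta$. It is enough to show that $s$ extends continuously to $\overline{D'}$. Indeed, suppose that $z_0,\dots,z_\mu$ are distinct points of $\Cl(w)\setminus I$. Choose functions $\theta_j$ with disjoint supports, $0\le\theta_j\le1$ and $\theta_j(z_j)=1$. The corresponding extensions equal $1$ at $w$. So $f^{-1}(w')$ meets all $\mu+1$ supports for $w'\in D'$ near $w$, which is impossible.

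Let $w_0\in D'$ with $t=\delta'(w_0)$ small, and let $B=B(w_0,t/4)$. By Theorem \ref{T3},
\begin{equation}\label{layer}
t^A\lesssim\delta\lesssim t^{1/A}\qquad\text{on }f^{-1}(B(w_0,3t/4)).
\end{equation}

We first show that most points of $B$ are far from $\Sigma$. The function $R=\prod_iJ\circ g_i$ is holomorphic on $D'$ and vanishes on $\Sigma$. By \eqref{layer} and Cauchy's estimates, $|R|\lesssim t^{-n\mu A}$ on $B(w_0,3t/4)$. The image of $\{|J|\le\lambda\}$ under $f$ has volume at most $\lambda^2\operatorname{vol}(D)$. Taking for $\lambda$ a small multiple of $t^n$, we find a point of $B(w_0,t/16)$ at which $|R|\gtrsim t^{n\mu}$. By Jensen's formula, the Riesz mass of $\log|R|$ in $B(w_0,t/2)$ is $\lesssim t^{2n-2}\log(1/t)$.

By Lelong's inequality, a ball of radius $r$ centered on $\Sigma$ carries mass $\gtrsim r^{2n-2}$. Take $r=t^{1+\gamma}$, where $\gamma>0$ is fixed below. A covering argument shows that the set $B_*$ of points of $B$ within distance $r$ of $\Sigma$ satisfies
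\begin{equation}\label{bad}
\operatorname{vol}(B_*)\lesssim r^2t^{2n-2}\log(1/t)\lesssim t^{2n+\gamma}.
\end{equation}

Let $w\in B\setminus B_*$. The branches $g_i$ are holomorphic on $B(w,r)$. Lemma \ref{discs} holds with a single exponent $\kappa$ in a neighborhood of the compact set $\partial D\cap\operatorname{supp}\theta$. Together with \eqref{layer}, it gives $|g_i'(w)|\lesssim t^{\kappa/A}/r$ whenever $g_i(w)\in\operatorname{supp}\theta$. We choose $\gamma=\kappa/(2A)$. Then the real gradient of $s$ satisfies $|ds|\lesssim t^{\gamma-1}$ almost everywhere on $B\setminus B_*$.

Next, $\sum|g_i|^2$ is a bounded plurisubharmonic function on $D'$, so $\int_B\sum|g_i'|^2\lesssim t^{2n-2}$. Off $\Sigma$ the function $s$ is locally Lipschitz, with $|ds|\lesssim\sum|g_i'|$. Since $\Sigma$ has real codimension two, $s\in W^{1,2}(B)$. By \eqref{bad} and the Cauchy--Schwarz inequality, the mean of $|ds|$ over $B$ is $\lesssim t^{\gamma/2-1}$. By Poincar\'e's inequality, the mean of $|s-c|$ over $B$ is $\lesssim t^{\gamma/2}$ for some constant $c$.

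Lemma \ref{fibers} gives $|s(w)-s(w')|\lesssim(|w-w'|/t)^{1/\mu}$ on $B$. Averaging over $B(w,\lambda t)$, where $w\in B(w_0,t/8)$ and $0<\lambda<1/8$, we get
\[ |s(w)-c|\lesssim\lambda^{1/\mu}+\lambda^{-2n}t^{\gamma/2}. \]
Take for $\lambda$ a small positive power of $t$. We conclude that the oscillation of $s$ on $B(w_0,t/8)$ is $\lesssim t^{\alpha}$ for a fixed $\alpha>0$. Summing a geometric series shows that $s$ converges uniformly along the inner normals to $\partial D'$. Since $s$ is continuous in $D'$, it extends continuously to $\overline{D'}$.
\end{proof}

\section{Regularity of the Jacobian}

In this section we prove the following result.

\begin{proposition}\label{main}
Let $E\subset\partial D$ be an untwisted compact set, possibly empty. Assume that $\Cl(w)\setminus E$ is finite for every $w\in\overline{D'}$. Then $Jf^\alpha\in C^\infty(\overline D)$ for every multiindex $\alpha$.
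\end{proposition}

For $\tau\ge1$, define holomorphic maps with values in $\ell^2$ by
\[ K(w)=\Big(\frac{\tau^{|\alpha|/2}w^\alpha}{\sqrt{\alpha!}}\Big)_{\alpha\in\mathbb N^n},\qquad U=J\cdot K\circ f. \]
Then $\langle K(w),K(w')\rangle=e^{\tau w\cdot\bar w'}$ and $U\in L^2(D)$.

\begin{lemma}\label{fock}
Let $Z$ be a holomorphic vector field on an open subset of $D$, let $\phi\in C_c^\infty(\C^n)$, and let $m\ge1$. Then, at every point,
\[ |Z^m(\phi(f)U)-\phi(f)Z^mU|\le C\tau^{-1/2}|Z^mU|, \]
where $C$ depends only on $\phi$, $m$ and $n$.
\end{lemma}

\begin{proof}
Fix $z$, and let $w=f(z)$. Since $Z\bar f=0$, the chain rule gives a polynomial $P$ of degree at most $m$ such that
\[ Z^m(J\cdot H\circ f)(z)=(P(\partial)H)(w) \]
for every smooth function $H$. Here $\partial=(\partial/\partial w_1,\dots,\partial/\partial w_n)$. Write $P(\xi+\tau\bar w)=\sum q_\beta\xi^\beta$. We have
\[ \langle K(w+a),K(w+a')\rangle=e^{\tau|w|^2}e^{\tau a\cdot\bar w}e^{\tau w\cdot\bar a'}e^{\tau a\cdot\bar a'}. \]
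Differentiating at $a=a'=0$, we get
\[ |P(\partial)K(w)|^2=e^{\tau|w|^2}\sum_\beta|q_\beta|^2\,\beta!\,\tau^{|\beta|}. \]
The same formula applies to the derivatives $P^{(\gamma)}$ of $P$. It shows that
\[ |P^{(\gamma)}(\partial)K(w)|\le(m/\tau)^{|\gamma|/2}|P(\partial)K(w)|. \]
The lemma now follows from Leibniz's formula $P(\partial)(\phi K)=\sum_\gamma\frac{\partial^\gamma\phi}{\gamma!}P^{(\gamma)}(\partial)K$.
\end{proof}

A {\em multiplier} is a finite sum of functions $\phi(f)\mathbf 1_\Omega$, where $\phi\in C_c^\infty(B)$ for some ball $B\subset\C^n$, and $\Omega$ is an open and closed subset of $f^{-1}(B)$. Multipliers are smooth on $D$. They satisfy the inequality of Lemma \ref{fock}, with a constant depending on the multiplier.

\begin{lemma}\label{approx}
Under the assumptions of Proposition \ref{main}, let $\chi\in C_c^\infty(\C^n)$ be locally constant near $E$, and let $\eta>0$. There is a multiplier $\Phi$ with $|\chi-\Phi|\le\eta$ on $D$, all of whose sets $\Omega$ lie in $\operatorname{supp}\chi$.
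\end{lemma}

\begin{proof}
Let $w\in\overline{D'}$. On $\Cl(w)$ the function $\chi$ takes finitely many values $c$. For small $\eta'\le\eta$, the open sets $\{|\chi-c|<\eta'\}$ are disjoint, and those with $c\ne0$ lie in $\operatorname{supp}\chi$. For a small ball $B$ centered at $w$, they partition $f^{-1}(B)$ into sets $\Omega_c$. Cover $\overline{D'}$ by finitely many such balls $B_i$, and take a subordinate partition of unity $\phi_i$. Then $\Phi=\sum_i\sum_{c\ne0}c\,\phi_i(f)\mathbf 1_{\Omega_{i,c}}$ has the required properties.
\end{proof}

\begin{lemma}\label{target}
Let $\phi$, $B$ and $\Omega$ be as in the definition of a multiplier, and let $m\ge0$. For every square integrable holomorphic map $h\colon\Omega\to\ell^2$,
\[ \Big|\int_\Omega\phi(f)\langle U,h\rangle\Big|\le C\Big(\int_\Omega\delta^m|h|^2\Big)^{1/2}, \]
where $C$ is independent of $h$.
\end{lemma}

\begin{proof}
On $(B\cap D')\setminus\Sigma$, put $\tilde h=\sum(h\circ g_i)\det g_i'$, where the sum runs over the branches with values in $\Omega$. This map is holomorphic and square integrable, so it extends across $\Sigma$. A change of variables gives
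\[ \int_\Omega\phi(f)\langle U,h\rangle=\int_{D'}\langle\phi K,\tilde h\rangle. \]
The map $\phi K$ is smooth on $\overline{D'}$. Use a partition of unity, and apply Lemma \ref{bell} on $D'$, with constant vector fields, to the pieces that meet $\partial D'$. For every $l$, the last integral is then bounded by a constant times
\[ \int_{B\cap D'}\delta'^{\,l}|\tilde h|\le\int_\Omega\delta'(f)^l|h||J|\lesssim\Big(\int_\Omega\delta^{2l/A}|h|^2\Big)^{1/2}. \]
Here we used Theorem \ref{T3} and $J\in L^2(D)$. Take $l\ge mA/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
We show by induction on $m$ that there are $\tau_0\le\tau_1\le\cdots$ such that
\begin{equation}\label{goal}
\int_D\delta^m|\nabla^mU|^2<\infty\qquad\text{for }\tau\ge\tau_m.
\end{equation}
This implies the proposition. Indeed, the mean value inequality then gives $|\nabla^m(Jf^\alpha)|\lesssim\delta^{-m/2-n}$ for every $m$. Integration along the normals shows that all derivatives of $Jf^\alpha$ are bounded.

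For $m=0$, \eqref{goal} holds with $\tau_0=1$. Let $m\ge1$ and $\tau\ge\tau_{m-1}$.

\smallskip
{\bf Step 1: Charts.} Suppose that $Z$ is holomorphic near a compact set $Q\subset\partial D$, and that $Z\varrho\ne0$ and $|\arg Z\varrho|<\pi/(2m)$ on $Q$. Let $\sigma_t$ be the flow of $\dot z=Z(z)$, and put $b=1/Z\varrho$. If $V$ is a small enough neighborhood of $Q$, there are $c,t_0>0$ such that
\begin{equation}\label{chart}
\mathrm{Re}\,b^j\ge c\ \text{ on }V\quad(0\le j\le m),\qquad \sigma_tz\in D,\quad\delta(\sigma_tz)\asymp\delta(z)+t
\end{equation}
for $z\in V\cap D$ and $0\le t\le t_0$. The orbits issuing from $\partial D$ give smooth coordinates $(p,x)$, with $p\in\partial D$ and $x\asymp\delta$, on a region containing all these points $\sigma_tz$. In these coordinates $\sigma_t$ is the translation $x\mapsto x+t$. All of this persists if a small constant vector is added to $Z$.

We apply this to $Q=E$, using the hypothesis. We also apply it to $Q=\{p\}$ for $p\in\partial D\setminus E$, with $Z$ constant and $\overline V\cap E=\emptyset$. In each case we choose $\chi\in C_c^\infty(V)$ with $0\le\chi\le1$ and $\chi=1$ near $Q$. Every such $\chi$ is locally constant near $E$. We keep finitely many triples $(V,\chi,Z)$ for which the interiors of the sets $\{\chi=1\}$ cover $\partial D$.

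Finally, we replace each $Z$ by the fields $Z+v$, where $v\in\{0,r,\dots,mr\}^n$ and $r>0$ is small. A polynomial of degree at most $m$ that vanishes on a translate of this grid is zero. So the $m$-th symmetric powers of the vectors $Z(z)+v$ span all symmetric $m$-tensors, and
\begin{equation}\label{span}
|\nabla^mU|\le C\sum_v|(Z+v)^mU|+C\sum_{i<m}|\nabla^iU|\qquad\text{on }V\cap D.
\end{equation}
We call the resulting triples $(V,\chi,Z)$ {\em charts}.

Let $0<\varepsilon\le1$. Put $\omega=\delta+\varepsilon$ and
\[ N^2=\int_D\delta^{2m}\omega^{-m}|\nabla^mU|^2 . \]
This is finite, since $\int_D\delta^{2m}|\nabla^mU|^2\lesssim\int_D|U|^2$ by Cauchy's estimates. By monotone convergence, it suffices to bound $N$ independently of $\varepsilon$.

In the rest of the proof, $C$ and $c$ are positive constants independent of $\varepsilon$, of $\tau$, and of the number $\eta$ in Step 4. We write $O(1)$ for quantities that are bounded independently of $\varepsilon$, but may depend on $\tau$ and $\eta$. By the induction hypothesis,
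\begin{equation}\label{lower}
\int_D\delta^{2m}\omega^{-m}|\nabla^iU|^2\le\int_D\delta^m|\nabla^iU|^2=O(1),\qquad i<m.
\end{equation}

\smallskip
{\bf Step 2: Test functions.} Fix a chart. Put $\Lambda=-Z$ and $\|G\|^2=\int_{V\cap D}\omega^m|G|^2$. On $V\cap D$, define the holomorphic maps
\[ y(z)=\int_0^{t_0}U(\sigma_tz)\,k(t)\,dt,\qquad h=\Lambda^my,\qquad\text{where}\quad k(t)=\frac{t^{m-1}e^{-t/\varepsilon}}{(m-1)!\,\varepsilon^m}. \]
The operator $\Lambda$ acts on $U(\sigma_tz)$ as $-d/dt$, and $k\mathbf 1_{t>0}$ is a fundamental solution of $(1+\varepsilon\,d/dt)^m$. Integrating by parts in $t$, we get
\begin{equation}\label{resolvent}
U=(1+\varepsilon\Lambda)^my+e.
\end{equation}
Here $e(z)$ is a combination of derivatives of $U$ at $\sigma_{t_0}z$, with coefficients that are exponentially small in $1/\varepsilon$. So $e$ and each of its derivatives are $O(1)$.

We claim that
\begin{equation}\label{hardy}
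\|h\|\le CN+O(1),\qquad\|\Lambda^iy\|=O(1)\quad(i<m).
\end{equation}
Since $\Lambda$ commutes with the flow, $\Lambda^iy(z)=\int_0^{t_0}(\Lambda^iU)(\sigma_tz)k(t)\,dt$. Considering separately the cases $\delta(z)\ge\varepsilon$ and $\delta(z)<\varepsilon$, we see from \eqref{chart} that
\[ \frac{\omega(z)^{m/2}\,\omega(\sigma_tz)^{m/2}}{\delta(\sigma_tz)^m}\,k(t)\le Ck(t)+\frac C{\delta(z)+t}. \]
Both kernels on the right define bounded operators on $L^2$ in the coordinate $x$. For the first this follows from $\int_0^\infty k=1$, and for the second from Hardy's inequality. Hence
\[ \|\Lambda^iy\|^2\le C\sum_{j\le i}\int_D\delta^{2m}\omega^{-m}|\nabla^jU|^2,\qquad i\le m, \]
and \eqref{hardy} follows from \eqref{lower}. In particular, $\Lambda^iy\in L^2(V\cap D)$ for $i\le m$.

Conversely, \eqref{resolvent} gives $\Lambda^mU=(1+\varepsilon\Lambda)^mh+O(1)$. Suppose that $\chi=1$ on the ball $B_z=B(z,\delta(z)/2)$. Then Cauchy's estimates give, at $z$,
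\[ \delta^{2m}\omega^{-m}|\Lambda^mU|^2\le\frac{C\,\omega^m}{\operatorname{vol}B_z}\int_{B_z}|h|^2+O(1). \]
For every $z$ close to $\partial D$, one of the functions $\chi$ equals $1$ on $B_z$. Integrating in $z$, and using \eqref{span} and \eqref{lower}, we get
\begin{equation}\label{converse}
N^2\le C\sum_{\rm charts}\int_D\chi\,\omega^m|h|^2+O(1).
\end{equation}

\smallskip
{\bf Step 3: A lower bound.} Insert \eqref{resolvent} in $\int_D\chi\langle U,h\rangle$, and expand $(1+\varepsilon\Lambda)^m$. Apply Lemma \ref{bell} to $F=\chi\Lambda^jy$ with $l=m-j$, and to $F=\chi e$ with $l=m$. Apart from the leading terms, every integrand is bounded by $C\omega^m|\Lambda^iy||h|$ with $i<m$, or by $O(1)\delta^m|h|$. So by \eqref{hardy},
\[ \int_D\chi\langle U,h\rangle=\sum_{j=0}^m\binom mj\frac{\varepsilon^j}{(m-j)!}\int_D\chi\,(b\varrho)^{m-j}|h|^2+O(1)\|h\|. \]
Taking real parts and using \eqref{chart}, we obtain
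\begin{equation}\label{garding}
c\int_D\chi\,\omega^m|h|^2\le\Big|\int_D\chi\langle U,h\rangle\Big|+O(1)\|h\|.
\end{equation}

\smallskip
{\bf Step 4: An upper bound.} Given $\eta>0$, let $\Phi$ be the multiplier that Lemma \ref{approx} associates with $\chi$. It is independent of $\tau$ and $\varepsilon$. By Lemma \ref{target},
\[ \Big|\int_D\Phi\langle U,h\rangle\Big|\le O(1)\|h\|. \]
Put $F=(\chi-\Phi)U$. By Lemma \ref{fock}, there is a constant $C_\eta$, independent of $\tau$ and $\varepsilon$, such that
\begin{align*}
|\Lambda^mF|&\le C(\eta+C_\eta\tau^{-1/2})|\nabla^mU|+O(1)\sum_{i<m}|\nabla^iU|,\\
|\Lambda^jF|&\le O(1)\sum_{i\le j}|\nabla^iU|,\qquad j<m.
\end{align*}
Thus Lemma \ref{bell} applies to $F$ with $l=m$. Write $\delta^m=(\delta^m\omega^{-m/2})\,\omega^{m/2}$, and use the Cauchy--Schwarz inequality and \eqref{lower}. Adding the bound for the term with $\Phi$, we get
\begin{equation}\label{upper}
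\Big|\int_D\chi\langle U,h\rangle\Big|\le C(\eta+C_\eta\tau^{-1/2})N\|h\|+O(1)\|h\|.
\end{equation}

\smallskip
{\bf Step 5: Conclusion.} Combining \eqref{converse}, \eqref{garding}, \eqref{upper} and \eqref{hardy}, we arrive at
\[ N^2\le C(\eta+C_\eta\tau^{-1/2})N^2+O(1)(N+1). \]
Choose $\eta$ with $C\eta\le1/4$. Then choose $\tau_m\ge\tau_{m-1}$ with $CC_\eta\tau_m^{-1/2}\le1/4$. Since $N$ is finite, it follows that $N=O(1)$ for $\tau\ge\tau_m$. This proves \eqref{goal}.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}

It remains to divide by $J$. The following lemma is a variant of the division theorem of \cite{BC, DF3}.

\begin{lemma}\label{division}
If $Jf^\alpha\in C^\infty(\overline D)$ for every $\alpha$, then $f\in C^\infty(\overline D)$.
\end{lemma}

\begin{proof}
We first show that for all $l\ge0$ and $\gamma>0$,
\begin{equation}\label{div}
|\nabla^lf|\le C_{l,\gamma}|J|^{-\gamma}.
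\end{equation}
This is clear for $l=0$. Let $l\ge1$ and $z\in D$, and let $P$ be the Taylor polynomial of degree $l-1$ of a component $f_j$ at $z$. Its coefficients are $\lesssim\Theta:=1+\sum_{i<l}|\nabla^if(z)|$. For an integer $q\ge1$, the binomial expansion and the hypothesis show that the derivatives of order $lq$ of $J(f_j-P)^q$ are $\lesssim\Theta^q$. At $z$, the derivative of order $lq$ in a direction $v$ is a fixed positive multiple of $J(z)(\partial_v^lf_j(z))^q$. Hence $|\nabla^lf(z)|\lesssim|J(z)|^{-1/q}\Theta$. Since $q$ is arbitrary, \eqref{div} follows by induction on $l$.

Now let $t=\delta(z)$ be small. By Lemma \ref{fibers} and Theorem \ref{T3}, the set $f(B(z,t/8))$ contains a ball of radius $\gtrsim t^{A+\mu}$. Comparing volumes, we find $z_1\in B(z,t/8)$ with $|J(z_1)|\ge t^{C}$, where $C$ is fixed. Put $M=\sup_D|J|$. The function $\log(M/|J|)$ is nonnegative and superharmonic, and $B(z,t/4)\subset B(z_1,t/2)\subset D$. So its mean over $B(z,t/4)$ is $\lesssim\log(1/t)$.

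Since $\log|\nabla^lf|$ is subharmonic, averaging the logarithm of \eqref{div} over $B(z,t/4)$ gives $|\nabla^lf(z)|\lesssim t^{-C'\gamma}$, with $C'$ independent of $\gamma$. Thus $|\nabla^lf|\lesssim\delta^{-1/2}$ for every $l$. Integration along the normals shows that all derivatives of $f$ are bounded.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Let $E$ be the set of points of infinite type of $\partial D$. It is untwisted by assumption, and it is empty in Theorem \ref{T1}. By Proposition \ref{cluster}, $\Cl(w)\setminus E$ is finite for every $w\in\overline{D'}$. Proposition \ref{main} and Lemma \ref{division} give $f\in C^\infty(\overline D)$.

Suppose that $f$ is biholomorphic. For the map $f^{-1}\colon D'\to D$, the cluster sets of Section 4 are single points, because $f$ is continuous on $\overline D$. So Proposition \ref{main}, with $E=\emptyset$, and Lemma \ref{division} apply to $f^{-1}$. Hence $f^{-1}\in C^\infty(\overline{D'})$, and $f$ is a diffeomorphism of the closures.
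\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A compact real-analytic hypersurface in $\C^n$ contains no complex curve \cite{DF2}, and is therefore of finite type \cite{DA}. By Theorem \ref{T1}, $f$ induces a smooth CR-map $\partial D\to\partial D'$. By \cite{DP3}, every continuous CR-map between smooth real-analytic hypersurfaces of finite type in $\C^n$ extends holomorphically to a neighborhood of the source.
\end{proof}

\begin{remark}
In the proof of Theorem \ref{T1}, finite type enters only through Lemma \ref{discs}. The proof of that lemma is stable under perturbations of $\varrho$ that are small in $C^{k+1}$. Moreover, domains with real-analytic boundary are dense among smoothly bounded domains. So the conclusion of Theorem \ref{T1} holds for all $D$ in a set of smoothly bounded domains that is open and dense in the $C^\infty$ topology, and for all smoothly bounded $D'$.
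\end{remark}

\end{document}
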